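\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Nor}{\mathcal N}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tmix}{\tau_{\rm mix}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathrm d}
\newcommand{\pk}{\mathsf p}
\newcommand{\Pk}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{The Metropolis-Adjusted Langevin Algorithm\\ does not need a warm start}
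\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For log-smooth and strongly log-concave targets on $\R^d$ with condition number $\kappa$, the Metropolis-Adjusted Langevin Algorithm (MALA) is known to mix in $\widetilde O(\kappa\sqrt d)$ steps from a warm start. From the usual Gaussian initialization at the mode, the best known bound is $\widetilde O(\kappa d)$, and this rate cannot be improved for arbitrary initializations of comparable warmness. We prove that unmodified MALA, with a fixed step size, nevertheless mixes in $\widetilde O(\kappa\sqrt d)$ steps from the Gaussian initialization, in total variation, KL divergence and Wasserstein distance. In chi-squared divergence it needs $\widetilde\Omega(\kappa d)$ steps. We also determine the dependence on the accuracy $\eps$ and the warmness $M_0$, up to powers of $\log(\kappa d)$: the optimal rate is $\kappa\sqrt d\log^{3/2}(1/\eps)$ from the Gaussian initialization and $\kappa\sqrt{d\log(M_0/\eps)}\,\log(1/\eps)$ from an $M_0$-warm start. The main tool is a dimension-free inequality for the Hessian of a log-density under a change of measure followed by Gaussian smoothing.
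\end{abstract}

\section{Introduction}

The Metropolis-Adjusted Langevin Algorithm (MALA) is a standard method for drawing accurate samples from a density $\pi\propto\exp(-V)$ on $\R^d$. Suppose that $V$ is $\alpha$-strongly convex and $\beta$-smooth, and put $\kappa=\beta/\alpha$. \citet{chewi21} showed that the dimension dependence of MALA on this class is $\widetilde\Theta(\sqrt d)$, provided that the initial density is at most $M_0\pi$ with $M_0$ polynomial in $d$.

This proviso asks for a good part of the sampling problem to be solved in advance. The initialization that one can write down is the Gaussian with covariance $\beta^{-1}I_d$ centered at the mode, and for it $M_0$ can be as large as $\kappa^{d/2}$. The difficulty is not an artefact of the proofs. At step sizes near $d^{-1/2}$ there can be \emph{traps}, sets of exponentially small measure from which nearly every proposal is rejected. By placing the initial distribution inside a trap, \citet{lee21} proved that MALA needs $\widetilde\Omega(\kappa d)$ steps from some $e^d$-warm start. MALA is accordingly described as taking $\sqrt d$ steps from a warm start and $d$ steps from a cold one \citep[see, e.g.,][]{zhang26}. That lower bound does not concern the Gaussian initialization, however, and so it leaves the following question open.

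\begin{quote}
How many steps does MALA need from the Gaussian initialization, uniformly over $\alpha$-strongly convex and $\beta$-smooth potentials?
\end{quote}

We show that the answer is $\widetilde\Theta(\kappa\sqrt d)$, the same as from a warm start. With high probability, the chain enters no trap on its way to equilibrium.

\medskip
\noindent{\bf Related work.}
The Gaussian initialization was analyzed by \citet{dwivedi19}. \citet{chen20} improved their bound to $\widetilde O(\kappa d+\kappa^{3/2}\sqrt d)$, and \citet{lee20} obtained $\widetilde O(\kappa d)$ with an averaging scheme. To our knowledge, no bound sublinear in $d$ was known for this class. Scaling limits for special targets point to the step size $d^{-1/2}$ in the transient phase \citep{christensen05,kuntz18}.

From a warm start, \citet{wu22} sharpened the bound of \citet{chewi21} to $O(\kappa\sqrt d\,L^3)$, where $L$ is of order $\log(\kappa dM_0/\eps)$, and showed that $\kappa\sqrt d$ is optimal up to logarithms. \citet{chen23} extended the upper bound to isoperimetric targets, with fewer logarithms.\footnote{Their stated bound, $\kappa\max\{\sqrt d,L\}\log(M_0/\eps)$, is smaller than that of our Theorem~\ref{thm:warm} by up to $\sqrt{\log(\kappa d)}$ when $M_0$ and $\eps$ are constants. Their step size does not shrink until $L$ exceeds $\sqrt d$, which is incompatible with Proposition~\ref{prop:traps} when $\log^2(\kappa d)\ll\log M_0\le\sqrt d$. The discrepancy appears to come from a factor, of the order of the moment being estimated, that is dropped at the end of the proof of their acceptance lemma. For polynomially warm starts it affects only logarithms.} \citet{qin26} bounded the $L^p(\pi)$ norm of the rejection probability by $O(\beta h\sqrt{p(d+p)})$, where $h$ is the step size, and proved that randomizing $h$ yields a spectral gap of $\widetilde\Omega(1/(\kappa\sqrt d))$. Each of the resulting mixing bounds is at least linear in $\log M_0$.

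\citet{altschuler24} reached the overall complexity $\widetilde O(\kappa\sqrt d)$ by using a second algorithm, underdamped Langevin Monte Carlo, to supply warm starts for MALA. Other samplers now have a smaller query complexity in terms of $d$ \citep{ccrz26,cclz26,openai26}. Our results concern the MALA chain itself.

\medskip
\noindent{\bf Our contributions.}
Theorem~\ref{thm:cold} removes the warm start from the upper bounds of \citet{chewi21} and \citet{wu22}. It improves the mixing time from the Gaussian initialization by a factor of $\sqrt d$, up to logarithms, with no additional smoothness and no change to the algorithm. Theorem~\ref{thm:warm} treats arbitrary $M_0$-warm starts and reduces the dependence on $M_0$ to essentially $\sqrt{\log M_0}$, which interpolates between the rates $\kappa\sqrt d$ and $\kappa d$.

Theorem~\ref{thm:lower} shows that both results are optimal up to powers of $\log(\kappa d)$, as long as $\log(M_0/\eps)$ is at most a small multiple of $d$. In particular, the dependence $\log(1/\eps)$ and $\log\log M_0$, about which \citet{chewi21} asked, cannot be combined with the rate $\sqrt d$. The same theorem shows that Theorem~\ref{thm:cold} fails in chi-squared divergence. This explains why methods that control the $L^2$ distance, such as the conductance profile, could not prove it.

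\medskip
\noindent{\bf Notation.}
Measures and their Lebesgue densities are denoted by the same symbol, and $\gamma_s=\Nor(0,sI_d)$. We write $D_2(\nu\,\|\,\mu)=\log\int\nu^2/\mu$ for the R\'enyi divergence of order two. For a symmetric matrix $H$, $H_+$ is its positive part and $\norm H_{\rm F}$ is its Frobenius norm. The symbols $\lesssim$, $\gtrsim$ and $O(\cdot)$ hide absolute constants.

\section{Preliminaries}

\subsection{Assumptions}\label{sec:assumptions}

The potential $V$ belongs to $C^2(\R^d)$, is minimized at the origin, and satisfies
\[
\alpha I_d\preceq\nabla^2V(x)\preceq\beta I_d\qquad\text{for all }x\in\R^d,
\]
where $\alpha>0$. Rescaling space by $\sqrt\beta$ reduces every statement below to the case $\beta=1$, $\alpha=1/\kappa$, and all proofs use this normalization.

\subsection{Metropolis-Adjusted Langevin Algorithm (MALA)}

From a state $x$, MALA with step size $h$ proposes $y\sim Q_x=Q(x,\cdot)=\Nor(x-h\nabla V(x),2hI_d)$. It moves to $y$ with probability $A(x,y)=1\wedge a(x,y)$, where $a(x,y)=\pi(y)Q(y,x)/(\pi(x)Q(x,y))$, and otherwise stays at $x$. Expanding the squares gives
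\begin{equation}\label{eq:loga}
-\log a(x,y)=V(y)-V(x)-\tfrac12\ip{y-x}{\nabla V(x)+\nabla V(y)}+\tfrac h4\bigl(\norm{\nabla V(y)}^2-\norm{\nabla V(x)}^2\bigr).
\end{equation}
Let $A(x)=\int Q(x,y)A(x,y)\,\D y>0$ be the probability of moving. The transition kernel $T$ is reversible with respect to $\pi$. We denote the iterates by $X_n$ and their laws by $\mu_n$. For a discrepancy $\mathsf d$, set
\[
\tmix(\eps,\mu_0;\mathsf d)=\inf\{n\ge0:\mathsf d(\mu_n,\pi)\le\eps\}.
\]
A distribution is \emph{$M$-warm} if it is at most $M\pi$. Since $\pi T=\pi$, this property passes from $\mu_0$ to every $\mu_n$. The \emph{Gaussian initialization} is $\mu_\star=\Nor(0,\beta^{-1}I_d)$. It is $\kappa^{d/2}$-warm, because $\alpha\norm x^2/2\le V(x)-V(0)\le\beta\norm x^2/2$.

\section{The Gaussian case}

From a warm start, MALA with a Gaussian target tolerates step sizes of order $d^{-1/3}$ \citep{chewi21}. Away from equilibrium it does not, as \citet{christensen05} observed. The following identity, proved in Appendix~\ref{app:gaussian}, makes this quantitative.

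\begin{lemma}\label{lem:gaussian}
Let $\pi=\gamma_2$, $h>0$ and $0<t<1$. If $x\sim\gamma_{2(1-t)}$ and $y\sim Q_x$, then
\[
\E A(x)\le\E a(x,y)=(1+th^2/4)^{-d/2}.
\]
\end{lemma}

With $\beta=1$, the choice $t=1/2$ corresponds to $\mu_\star$. Thus the chain freezes at its first state once $h\gg\sqrt{(\log d)/d}$, and $d^{-1/2}$ is essentially the largest step size one can hope for.

For this target the acceptance probability depends only on $\norm x$, which is easy to follow along the chain. For a general potential, the traps depend on the oscillations of $\nabla^2V$ at the length scale $\sqrt h$ and have no simple description. We will therefore follow the regularity of the law of the chain instead of its location.

\section{Upper bound}\label{sec:upper}

Our argument uses only two properties of the initialization.

\begin{definition}[feasible start]
A distribution $\mu_0$ is a \emph{feasible start} if it is $(e\kappa)^d$-warm and is the convolution of some probability measure with $\Nor(0,(2\beta)^{-1}I_d)$.
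\end{definition}

The Gaussian initialization $\mu_\star$ is feasible. So is $\Nor(x_0,(2\beta)^{-1}I_d)$ whenever $\beta\norm{x_0}^2\le d/2$, since its warmness is at most $(2\kappa)^{d/2}\exp(\beta\norm{x_0}^2)$. The mode therefore need not be known exactly.

\begin{theorem}\label{thm:cold}
There is an absolute constant $c>0$ with the following property. Let $\pi$ satisfy the assumptions of Section~\ref{sec:assumptions}, let $0<\eps\le1/2$, and put $L=\log(2\kappa d/\eps)$. From any feasible start $\mu_0$, MALA with step size
\begin{equation}\label{eq:step}
h=\frac{c}{\beta\sqrt{L\,(d+L)}}
\end{equation}
satisfies
\[
\tmix(\eps,\mu_0;\mathsf d)\lesssim\kappa\sqrt{d+L}\;L^{3/2}
\qquad\text{for each }\mathsf d\in\{\TV,\ \sqrt{\KL},\ \sqrt\alpha\,W_2\}.
\]
\end{theorem}

A small part of the proof already gives the following result on general warm starts.

\begin{theorem}\label{thm:warm}
In the same setting, let $\mu_0$ be any $M_0$-warm distribution and put $L=\log(2\kappa dM_0/\eps)$. With the step size~\eqref{eq:step} and for the same three discrepancies,
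\[
\tmix(\eps,\mu_0;\mathsf d)\lesssim\kappa\sqrt{L\,(d+L)}\,\log\frac{\log(eM_0)}{\eps}.
\]
\end{theorem}

We now describe the two tools behind these theorems. The first replaces conductance by entropy. Let $\bar Q$ be the time-$h$ transition kernel of the Langevin diffusion
\begin{equation}\label{eq:sde}
\D\bar X_t=-\nabla V(\bar X_t)\,\D t+\sqrt2\,\D B_t .
\end{equation}
The idea of comparing MALA with $\bar Q$ is taken from \citet{chewi21}. We use it in the form of an approximate minorization $T\ge e^{-2}\bar Q$, whose defect is
\[
\eta(x)=\int\bigl(e^{-2}\bar Q(x,y)-Q(x,y)A(x,y)\bigr)_+\,\D y\in[0,1].
\]

\begin{lemma}\label{lem:entropy}
If $\alpha h\le1/2$, then for every $\mu_0\ll\pi$ and $n\ge0$,
\[
\norm{\mu_n-\pi}_{\TV}\le e^{-\alpha hn/16}\sqrt{\KL(\mu_0\,\|\,\pi)}+3\sum_{k=0}^n\int\eta\,\D\mu_k .
\]
\end{lemma}
\begin{proof}See Appendix~\ref{app:entropy}.\end{proof}

The defect is negligible at points where the gradient is moderate and
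\[
F(x)=\E_{y\sim Q_x}[-\log a(x,y)]
\]
is at most $1/2$. As in other localized analyses of Metropolis chains \citep{eberle14,oberdorster26}, it remains to show that the chain stays among such points. From a feasible start this cannot be deduced from a bound on their $\pi$-measure, since the chain may begin in a region of exponentially small measure.

We show that $F$ can have a large average only under a distribution whose proposals are sharply peaked in many directions. For a smooth positive density $\mu$, define its \emph{peakedness} by
\[
\pk_\mu(x)=\bigl\lVert\bigl(-\nabla^2\log\mu(x)\bigr)_+\bigr\rVert_{\rm F},\qquad
\Pk_\lambda(\mu)=\frac1\lambda\log\int e^{\lambda\pk_\mu}\,\D\mu,\qquad
\Pk_0(\mu)=\int\pk_\mu\,\D\mu .
\]
By Jensen's inequality, $\Pk_\lambda$ is nondecreasing in $\lambda\ge0$. Call a density \emph{regular} if it equals $\rho*\gamma_t$ for a compactly supported probability measure $\rho$ and some $t>0$. Our second tool is the following inequality.

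\begin{theorem}\label{thm:peak}
Let $\mu,\nu$ be regular densities and let $s,K>0$. If $D_2(\nu\,\|\,\mu)\le K$, then
\[
\Pk_{s\sqrt K/4}(\nu*\gamma_s)\le\Pk_{s\sqrt K}(\mu)+\frac{4\sqrt K}{s}.
\]
Moreover, $\Pk_\lambda(\mu*\gamma_s)\le\Pk_\lambda(\mu)$ for all $\lambda\ge0$.
\end{theorem}
\begin{proof}See Appendix~\ref{app:peak}.\end{proof}

Smoothing alone gives the bound $\sqrt d/s$. Theorem~\ref{thm:peak} replaces $d$ by $K$, and because the first term on its right side has coefficient one, it can be iterated over many scales.

To see how it is used, take $\beta=1$ and consider $m$ consecutive accepted moves, which inject Gaussian noise of variance $s=2mh$. The Metropolis filter changes the law of this noise by $O(m)$ in R\'enyi divergence, and the variation of the drift costs about $s^2d$. The peakedness created at this scale is thus about $1/(h\sqrt m)+\sqrt d$. Summing over $m=1,4,16,\dots$ gives $\widetilde O(1/h+\sqrt d)$. The average of $F$ is roughly $h^2\sqrt d$ times the peakedness, so it is small for $h$ slightly below $d^{-1/2}$. Appendix~\ref{app:upper} gives the full proof.

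\section{Lower bound}

The next theorem applies to every fixed step size.

\begin{theorem}\label{thm:lower}
There are absolute constants $c,C>0$ with the following property. Let $d\ge C$, $4\le\kappa\le e^{c\sqrt d}$ and $0<\eps\le c$, and put $\Lambda=\log(\kappa d)$. For every $h>0$, each of the following statements holds for some target satisfying the assumptions of Section~\ref{sec:assumptions}.
\begin{enumerate}
\item[(a)] If $\log(1/\eps)\le cd$, then $\tmix(\eps,\mu_\star;\TV)\gtrsim\Lambda^{-2}\,\kappa\sqrt d\,\log^{3/2}(1/\eps)$.
\item[(b)] $\tmix(\eps,\mu_\star;\sqrt{\chi^2})\gtrsim\Lambda^{-1}\kappa d$.
\item[(c)] If $M_0\ge2$ and $\log(M_0/\eps)\le cd$, then some $M_0$-warm $\mu_0$ has
\[
\tmix(\eps,\mu_0;\TV)\gtrsim\Lambda^{-1}\,\kappa\sqrt{d\log(M_0/\eps)}\,\log(1/\eps).
\]
\end{enumerate}
\end{theorem}

Parts (a) and (c) match Theorems~\ref{thm:cold} and~\ref{thm:warm} up to powers of $\Lambda$, which involves neither $\eps$ nor $M_0$. The hard targets are Gaussians and the cosine perturbations of Gaussians introduced by \citet{chewi21}, with the period tied to the step size as in \citet{lee21}. What we add is an estimate of the size of their traps: traps of probability $e^{-\ell}$, under $\pi$ or under $\mu_\star$, appear as soon as $\beta h\gg\Lambda/\sqrt{d\ell}$. The proof is in Appendix~\ref{app:lower}.

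\section{Conclusion}

MALA attains its warm-start complexity from the Gaussian initialization, although it does not do so from every initialization of the same warmness. Two questions remain.

\medskip
\noindent{\bf Logarithmic factors.} Our upper and lower bounds differ by powers of $\log(\kappa d)$. For constant accuracy, we do not know whether the factor $\sqrt L$ can be removed from the step size~\eqref{eq:step}.

\medskip
\noindent{\bf Other adjusted chains.} Our bound on the peakedness uses nothing about the filter except that it multiplies the density of the noise by a bounded factor at each accepted move. It may therefore be useful for other adjusted diffusions. Kinetic schemes would require a version of Theorem~\ref{thm:peak} for degenerate noise.

\appendix

\section{Proof of the upper bound}\label{app:upper}

\subsection{High-level overview of the proof}

Write $g=\nabla V$, which is $1$-Lipschitz under our normalization. We parametrize the step size by a number $\ell$:
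\begin{equation}\label{eq:params}
\ell\ge8\log(2\kappa d),\qquad\Gamma=\sqrt{\ell\,(d+\ell)},\qquad h=c_0/\Gamma .
\end{equation}
Here $c_0$ is a sufficiently small absolute constant. Until Section~\ref{app:finish}, implied constants do not depend on $c_0$. We often use that $\ell\ge4$, $h\ell\le c_0$, $h\sqrt{d\ell}\le c_0$ and $h^2(d+\ell)=c_0^2/\ell$. The compact set $\{\norm g\le\Gamma\}$ splits into a good and a bad part:
\[
\cG=\{\norm g\le\Gamma,\ F\le1/2\},\qquad\cB=\{\norm g\le\Gamma,\ F>1/2\}.
\]
The proof has five steps.
\begin{enumerate}
\item Section~\ref{app:entropy} proves Lemma~\ref{lem:entropy} and shows that $\eta$ is negligible on $\cG$.
\item Section~\ref{app:peak} proves Theorem~\ref{thm:peak}.
\item Section~\ref{app:accept} bounds averages of $F$ in terms of peakedness.
\item Section~\ref{app:multi} combines the last two steps to show that the chain avoids $\cB$.
\item Section~\ref{app:finish} deduces Theorems~\ref{thm:cold} and~\ref{thm:warm}.
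\end{enumerate}

\subsection{Comparison with the Langevin diffusion}\label{app:entropy}

We use three standard facts \citep{bgl14}. The kernel $\bar Q$ is $\pi$-reversible; $\KL(\mu\bar Q\,\|\,\pi)\le e^{-2\alpha h}\KL(\mu\,\|\,\pi)$; and $\alpha W_2^2(\mu,\pi)\le2\KL(\mu\,\|\,\pi)$.

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Let $\theta=e^{-2}$, and let $S$ be the kernel with density $\min\{\theta\bar Q,QA\}$. It is reversible and has mass $\theta-\eta(x)$ at $x$. Hence $U=T-S$ is a nonnegative reversible kernel of mass $1-\theta+\eta(x)$. Put
\[
r(x)=\frac{1-\theta}{1-\theta+\eta(x)},\qquad U'(x,\D y)=\min\{r(x),r(y)\}\,U(x,\D y).
\]
The kernel $U'$ is reversible and has mass at most $1-\theta$. Adding the missing mass on the diagonal turns it into $(1-\theta)R$ for a reversible Markov kernel $R$. Let $\widetilde T=\theta\bar Q+(1-\theta)R$. By convexity and data processing,
\[
\KL(\mu\widetilde T\,\|\,\pi)\le(\theta e^{-2\alpha h}+1-\theta)\KL(\mu\,\|\,\pi)\le e^{-\alpha h/8}\KL(\mu\,\|\,\pi).
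\]
Pinsker's inequality then bounds $\norm{\mu_0\widetilde T^n-\pi}_{\TV}$ by the first term of the lemma.

Both $T$ and $\widetilde T$ dominate $S+U'$. Since $1-r\le\eta/(1-\theta)$ and $U\le T$,
\[
\norm{T_x-\widetilde T_x}_{\TV}\le(U-U')(x,\R^d)\le\frac{\eta(x)+(T\eta)(x)}{1-\theta}.
\]
The identity $\mu_n-\mu_0\widetilde T^n=\sum_{k<n}\mu_k(T-\widetilde T)\widetilde T^{n-1-k}$ and the bound $2/(1-\theta)\le3$ finish the proof.
\end{proof}

The next lemma is the known sub-Gaussianity of the score \citep{negrea22}; see also \citet{lee20}.

\begin{lemma}\label{lem:grad}
$\pi(\norm g>\Gamma)\le(e\kappa)^{-d}e^{-\ell}$.
\end{lemma}
\begin{proof}
Smoothness gives $\pi(x)e^{\ip v{g(x)}}\le\pi(x-v)e^{\norm v^2/2}$, so $\E_\pi e^{\ip vg}\le e^{\norm v^2/2}$. Averaging over $v\sim\gamma_{1/2}$ yields $\E_\pi e^{\norm g^2/4}\le2^{d/2}$. Now apply Markov's inequality and~\eqref{eq:params}.
\end{proof}

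\begin{lemma}\label{lem:girsanov}
If $\norm{g(x)}\le\Gamma$, then $\int(e^{-1}\bar Q(x,y)-Q(x,y))_+\,\D y\le2e^{-\ell}$.
\end{lemma}
\begin{proof}
Start~\eqref{eq:sde} at $x$ and let $N_t=2^{-1/2}\int_0^t\ip{g(\bar X_s)-g(x)}{\D B_s}$. By Girsanov's theorem, as in \citet[Appendix~A.3]{chewi21}, $Q_x(E)=\E[Z\mathbf 1\{\bar X_h\in E\}]$ with $Z=\exp(N_h-\frac12\langle N\rangle_h)$. The integral in the lemma is therefore at most $\Pr(Z<e^{-1})$.

Let $B^*=\sup_{t\le h}\norm{B_t}$. Doob's inequality for $\exp(\norm{B_t}^2/(4h))$ shows that $(B^*)^2\le4h(d+\ell)$ with probability at least $1-e^{-\ell}$. Since $g$ is $1$-Lipschitz and $h\le1/2$, we have $\sup_{t\le h}\norm{\bar X_t-x}\le2(h\Gamma+\sqrt2B^*)$. On the event just described,
\[
\langle N\rangle_h\le4h^3\Gamma^2+32h^2(d+\ell)\le36c_0^2/\ell\le1/(8\ell).
\]
The exponential martingale inequality gives $\Pr(N_h\le-1/2,\ \langle N\rangle_h\le1/(8\ell))\le e^{-\ell}$. Outside these two exceptional events, $Z\ge e^{-1}$.
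\end{proof}

\begin{lemma}\label{lem:good}
We have $\int\eta\,\D\pi\le6e^{-\ell}$. If $x\in\cG$, then $\eta(x)\le3e^{-\ell}$ and $A(x)\ge1/3$.
\end{lemma}
\begin{proof}
The function $\pi(x)\bar Q(x,y)$ is symmetric, and $\pi(x)Q(x,y)A(x,y)$ is the minimum of $\pi(x)Q(x,y)$ and its transpose. Hence
\[
\int\eta\,\D\pi\le2\iint\pi(x)\bigl(e^{-2}\bar Q(x,y)-Q(x,y)\bigr)_+\,\D y\,\D x\le6e^{-\ell}
\]
by Lemmas~\ref{lem:grad} and~\ref{lem:girsanov}. This is a one-sided form of the projection property used by \citet{chewi21}.

Now let $x\in\cG$. Write $y=x-hg(x)+\sqrt{2h}\,\xi$ with $\xi\sim\gamma_1$, and let $f(\xi)=-\log a(x,y)$. Differentiating~\eqref{eq:loga} gives
\begin{equation}\label{eq:dloga}
\norm{\nabla_y\log a(x,y)}=\tfrac12\bigl\lVert g(y)-g(x)-\nabla^2V(y)\bigl(y-x-hg(y)\bigr)\bigr\rVert\le\norm{y-x}+\tfrac h2\norm{g(y)}.
\end{equation}
Thus $\norm{\nabla f(\xi)}\lesssim h\norm\xi+h^{3/2}\Gamma$. The Gaussian inequality $\norm{f-\E f}_{L^p}\lesssim\sqrt p\,\norm{\nabla f}_{L^p}$, valid for $p\ge1$ \citep{pisier86}, yields
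\[
\norm{f-F(x)}_{L^\ell}\lesssim\sqrt\ell\,\bigl(h\sqrt{d+\ell}+h^{3/2}\Gamma\bigr)\lesssim c_0 .
\]
For small $c_0$ the left side is at most $1/(2e)$. As $F(x)\le1/2$, Markov's inequality gives $Q_x(a(x,\cdot)<e^{-1})\le e^{-\ell}$. It follows that $A(x)\ge e^{-1}(1-e^{-\ell})\ge1/3$. The bound on $\eta(x)$ follows from Lemma~\ref{lem:girsanov} and
\[
(e^{-2}\bar Q-QA)_+\le e^{-1}(e^{-1}\bar Q-Q)_++Q\,(e^{-1}-A)_+ .\qedhere
\]
\end{proof}

\subsection{Proof of the peakedness inequality}\label{app:peak}

If $X\sim\nu$ and $Y=X+\sqrt u\,\xi$ with an independent $\xi\sim\gamma_1$, differentiation under the integral gives
\begin{equation}\label{eq:tweedie}
-\nabla^2\log(\nu*\gamma_u)(y)=u^{-1}I_d-u^{-2}\Cov(X\mid Y=y),\qquad\text{so}\qquad\pk_{\nu*\gamma_u}\le\sqrt d/u .
\end{equation}
In particular, the logarithm of a regular density $\rho*\gamma_t$ has a bounded Hessian. The density and its derivatives have Gaussian decay. These bounds are locally uniform in $t>0$, and they justify the integrations by parts below. We also use
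\begin{equation}\label{eq:dual}
\norm{H_+}_{\rm F}=\max\{\ip HU:U\succeq0,\ \norm U_{\rm F}\le1\}.
\end{equation}
This formula shows that $H\mapsto\norm{H_+}_{\rm F}$ is convex, subadditive and monotone in the Loewner order. It also shows that $\norm{(WHW)_+}_{\rm F}\le\norm{H_+}_{\rm F}$ for every symmetric contraction $W$.

We begin with a pointwise estimate in terms of relative Fisher information.

\begin{lemma}\label{lem:static}
Let $\mu,\nu$ be regular, let $\varphi=\log(\nu/\mu)$, and let $X,Y$ be as above. For every $y$,
\[
\pk_{\nu*\gamma_u}(y)\le\E[\pk_\mu(X)\mid Y=y]+u^{-1/2}\,\E\bigl[\norm{\nabla\varphi(X)}^2\mid Y=y\bigr]^{1/2}.
\]
\end{lemma}
\begin{proof}
All expectations in this proof are conditional on $Y=y$. The score of the conditional law of $X$ is
\[
\sigma=\nabla\log\mu(X)+(y-X)/u+\nabla\varphi(X).
\]
Let $J=\E[\sigma\sigma^\top]$. Integration by parts gives $\E[f(X)\sigma^\top]=-\E\nabla f(X)$ for smooth Lipschitz vector fields $f$. Taking $f(x)=x-\E X$ shows that $J$ is invertible and gives the Cram\'er--Rao bound $\Cov(X)\succeq J^{-1}$. Taking $f(x)=\nabla\log\mu(x)+(y-x)/u$ gives
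\[
J-u^{-1}I_d=H+E,\qquad H=\E[-\nabla^2\log\mu(X)],\qquad E=\E[\nabla\varphi(X)\,\sigma^\top].
\]
Let $\Pi$ be the spectral projector of $J$ onto the eigenvalues that are at least $1/u$, and let $W=(uJ)^{-1/2}\Pi$. Then $W$ is a symmetric contraction, and diagonalizing $J$ shows that
\[
(u^{-1}I_d-u^{-2}J^{-1})_+=W(J-u^{-1}I_d)W=WHW+WEW .
\]
By~\eqref{eq:tweedie} and~\eqref{eq:dual},
\[
\pk_{\nu*\gamma_u}(y)\le\norm{H_+}_{\rm F}+\norm{WEW}_{\rm F}\le\E\pk_\mu(X)+u^{-1/2}\bigl\lVert\E[\nabla\varphi(X)\,(J^{-1/2}\sigma)^\top]\bigr\rVert_{\rm F}.
\]
The coordinates of $J^{-1/2}\sigma$ are orthonormal random variables. By Bessel's inequality, the square of the last norm is at most $\E\norm{\nabla\varphi(X)}^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peak}]
The second assertion follows from Lemma~\ref{lem:static} with $\nu=\mu$ and Jensen's inequality.

For the first, within this proof write $\mu_t=\mu*\gamma_t$, $\nu_t=\nu*\gamma_t$ and $\varphi_t=\log(\nu_t/\mu_t)$. Let $X_t=X_0+B_t$, where $X_0\sim\nu$ is independent of the Brownian motion $B$. Since $\mu_t$ and $\nu_t$ solve the heat equation,
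\[
(\partial_t-\tfrac12\Delta)(\nu_t\varphi_t)=-\tfrac12\nu_t\norm{\nabla\varphi_t}^2 .
\]
Applying Duhamel's formula on $[0,s]$ and dividing by $\nu_s$, we obtain
\[
k:=\frac12\int_0^s\E\bigl[\norm{\nabla\varphi_t(X_t)}^2\mid X_s\bigr]\,\D t=\E[\varphi_0(X_0)-\varphi_s(X_s)\mid X_s].
\]
This is a conditional form of the relative de Bruijn identity \citep[cf.][]{verdu10}. Since $\E e^{\varphi_0(X_0)}\le e^K$ and $\E e^{-\varphi_s(X_s)}=1$, the Jensen and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq:k}
\E e^{k/2}\le e^{K/2}.
\end{equation}

Apply Lemma~\ref{lem:static} to $(\mu_t,\nu_t)$ with $u=s-t$, and average over $t\in[0,s/2]$. Using $u\ge s/2$ and Cauchy--Schwarz in $t$,
\[
\pk_{\nu_s}(X_s)\le Z+\frac{\sqrt{8k}}s,\qquad Z=\frac2s\int_0^{s/2}\E[\pk_{\mu_t}(X_t)\mid X_s]\,\D t .
\]
Fix $\lambda>0$. By data processing, $D_2(\nu_t\,\|\,\mu_t)\le K$. Jensen's inequality, Cauchy--Schwarz and the second assertion therefore give
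\[
\E e^{2\lambda Z}\le\sup_t\int e^{2\lambda\pk_{\mu_t}}\,\D\nu_t\le e^{K/2}\sup_t\Bigl(\int e^{4\lambda\pk_{\mu_t}}\,\D\mu_t\Bigr)^{1/2}\le e^{K/2+2\lambda\Pk_{4\lambda}(\mu)}.
\]
Also $2\lambda\sqrt{8k}/s\le k/2+16\lambda^2/s^2$, so~\eqref{eq:k} gives $\E e^{2\lambda\sqrt{8k}/s}\le e^{K/2+16\lambda^2/s^2}$. One more application of Cauchy--Schwarz yields
\[
\Pk_\lambda(\nu_s)\le\Pk_{4\lambda}(\mu)+\frac K{2\lambda}+\frac{8\lambda}{s^2}.
\]
Take $\lambda=s\sqrt K/4$.
\end{proof}

\subsection{From peakedness to acceptance}\label{app:accept}

\begin{lemma}\label{lem:F}
Let $x$ be a random vector with $\norm{g(x)}\le\Gamma$ almost surely. Let $\rho$ be the law of $z=x-hg(x)$, and put $P(s)=\Pk_0(\rho*\gamma_s)$. Then
\[
\E F(x)\le\frac{\sqrt d}4\int_0^{2h}sP(s)\,\D s+c_0\,d^{1/4}\int_0^{2h}\sqrt{P(s)}\,\D s+\frac{c_0^2}2 .
\]
\end{lemma}
\begin{proof}
Write the proposal as $y=z+w$ with an independent $w\sim\gamma_{2h}$. We have
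\[
V(z)-V(x)\le(-h+h^2/2)\norm{g(x)}^2,\qquad\norm{g(z)}\le\norm{g(x)},
\]
the latter because $g(z)=(I_d-hH)g(x)$ for some $0\preceq H\preceq I_d$. Insert these bounds into~\eqref{eq:loga}, together with $y-x=w-hg(x)$ and $2\ip{g(x)}{g(y)}\le\norm{g(x)}^2+\norm{g(y)}^2$. This gives
\[
-\log a(x,y)\le V(y)-V(z)-\tfrac12\ip w{g(x)+g(y)}+\tfrac h2\bigl(\norm{g(y)}^2-\norm{g(z)}^2\bigr)+\tfrac12h^2\Gamma^2 .
\]
Let $\rho_s=\rho*\gamma_s$, $\phi(s)=\int V\,\D\rho_s$ and $\psi(s)=\int\norm g^2\,\D\rho_s$. Gaussian integration by parts gives $\E\ip w{g(y)}=2h\,\E\Delta V(y)=4h\phi'(2h)$, while $\E\ip w{g(x)}=0$. Hence
\begin{equation}\label{eq:Fsplit}
\E F(x)\le\bigl[\phi(2h)-\phi(0)-2h\phi'(2h)\bigr]+\tfrac h2\bigl[\psi(2h)-\psi(0)\bigr]+c_0^2/2 .
\end{equation}
Since $\phi'$ is bounded, the first bracket equals $-\int_0^{2h}s\phi''(s)\,\D s$. We have $\nabla^2V\succeq0$, $\norm{\nabla^2V}_{\rm F}\le\sqrt d$ and $\nabla^2\rho_s\succeq\rho_s\nabla^2\log\rho_s$. So~\eqref{eq:dual} gives
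\[
-\phi''(s)=-\frac14\int V\Delta^2\rho_s=\frac14\int\ip{\nabla^2V}{-\nabla^2\rho_s}\le\frac{\sqrt d}4P(s).
\]
For the second bracket, note that $\int\norm{\nabla\log\rho_s}^2\,\D\rho_s=-\int\Delta\log\rho_s\,\D\rho_s\le\sqrt d\,P(s)$ and $\sqrt{\psi(s)}\le\Gamma+\sqrt{sd}\le2\Gamma$. Therefore
\[
\psi'(s)=-\int\ip{\nabla^2V\,g}{\nabla\log\rho_s}\,\D\rho_s\le2\Gamma d^{1/4}\sqrt{P(s)}.
\]
Substitute both bounds into~\eqref{eq:Fsplit}.
\end{proof}

\subsection{Multiscale argument}\label{app:multi}

Let $Y_0=X_0$, and let $Y_k$ be the $k$-th accepted proposal. This is a Markov chain with transition density $Q(x,y)A(x,y)/A(x)$.

\begin{proposition}\label{prop:avoid}
From a feasible start, for every $j\ge0$,
\[
\Pr(Y_0,\dots,Y_{j-1}\in\cG,\ Y_j\in\cB)\le e^{-\ell}.
\]
\end{proposition}

Fix $j$ and suppose, for a contradiction, that this probability exceeds $e^{-\ell}$. We first define a sequence of approximations, one for each scale, to the mean of the proposal made from $Y_j$.

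\medskip
\noindent{\bf Scales.} Put $s_r=2h\,4^r$, and let $r_*$ be the largest integer with $s_{r_*}\le1/20$. Then $r_*\ge1$ and $s_{r_*}>1/80$.

\medskip
\noindent{\bf Negative times.} A feasible start has a Gaussian component of variance $1/2>s_{r_*}$. We may therefore realize $Y_0$ as the endpoint of a random walk $(Y_k)_{-4^{r_*}\le k\le0}$ with independent $\gamma_{2h}$ increments. For all $k\ge-4^{r_*}$, write
\[
Y_{k+1}=Y_k-h\,\mathbf 1\{k\ge0\}\,g(Y_k)+w_k .
\]
By Lemma~\ref{lem:good}, the conditional density of $w_k$ given the past is at most $3\gamma_{2h}$ whenever $k<0$ or $Y_k\in\cG$.

\medskip
\noindent{\bf Conditioning.} Let $\cG_k=\cG$ for $0\le k<j$ and $\cG_j=\cB$. For $k<0$, let $\cG_k$ be a large ball. Define the decreasing events
\[
E_i=\{Y_k\in\cG_k\text{ for all }-4^{r_*}\le k\le i\},\qquad i\le j.
\]
If the ball is large enough, then $\Pr(E_j)\ge e^{-\ell}$.

\medskip
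\noindent{\bf Approximations.} With $i^+=\max\{i,0\}$, define
\[
Z_i=Y_i-h\,(j+1-i^+)\,g(Y_i).
\]
This is the prediction of $Y_{j+1}$ obtained by freezing the drift at time $i$. For $0\le r\le r_*$, put $i_r=j+1-4^r$ and let $\rho^{(r)}$ be the law of $Z_{i_r}$ given $E_{i_r}$. These laws have compact support. In particular, $\rho^{(0)}$ is the law of $Y_j-hg(Y_j)$ given $E_j$.

\begin{lemma}\label{lem:renyi}
For $0\le r<r_*$ and $u\ge96s_r^3$,
\[
D_2\bigl(\rho^{(r)}*\gamma_u\,\big\|\,\rho^{(r+1)}*\gamma_{3s_r+u}\bigr)\le2\ell+8\cdot4^r+\frac{48\,(s_r^3d+s_r^4\Gamma^2)}u .
\]
\end{lemma}
\begin{proof}
Write $i=i_{r+1}$, $b=i_r$, $s=s_r$ and $m=b-i=3\cdot4^r$, so that $2hm=3s$ and $h(j+1-i)=2s$. Let $W_k=w_i+\dots+w_{k-1}$ and $W^*=\max_{i\le k\le b}\norm{W_k}$. Then $Z_b=Z_i+W_b+\Delta$, where
\[
\Delta=-h\sum_{k=i^+}^{b^+-1}\bigl(g(Y_k)-g(Y_i)\bigr)-h\,(j+1-b^+)\bigl(g(Y_b)-g(Y_i)\bigr)
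\]
is a function of $(Y_i,w_i,\dots,w_{b-1})$. Let $S$ be the set of values of this vector for which $Y_k\in\cG_k$ for all $i\le k\le b$. On $S$ we have $\norm{Y_k-Y_i}\le W^*+mh\Gamma$, and therefore
\begin{equation}\label{eq:Delta}
\norm\Delta\le2sW^*+3s^2\Gamma .
\end{equation}

We compare two laws for a vector $(Y_i,w_i,\dots,w_{b-1},v)$. Under the first, $\mathbf P$, the chain is conditioned on $E_b$ and $v=\Delta+\sqrt u\,\xi$ with an independent $\xi\sim\gamma_1$. The second, $\mathbf P'$, is the product of the law of $Y_i$ given $E_i$, of $m$ copies of $\gamma_{2h}$, and of $\gamma_u$. The variable $Z_i+W_b+v$ has law $\rho^{(r)}*\gamma_u$ under $\mathbf P$ and $\rho^{(r+1)}*\gamma_{3s+u}$ under $\mathbf P'$. Moreover,
\[
\frac{\D\mathbf P}{\D\mathbf P'}\le\frac{\Pr(E_i)}{\Pr(E_b)}\,3^m\,\mathbf 1_S\,\frac{\gamma_u(v-\Delta)}{\gamma_u(v)},\qquad\frac{\Pr(E_i)}{\Pr(E_b)}\le e^\ell .
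\]
Squaring, integrating out $v$, and using~\eqref{eq:Delta}, we find
\[
e^{D_2(\mathbf P\,\|\,\mathbf P')}\le e^{2\ell}9^m\,\E'\bigl[\mathbf 1_Se^{\norm\Delta^2/u}\bigr]\le e^{2\ell}9^me^{18s^4\Gamma^2/u}\,\E'e^{8s^2(W^*)^2/u}.
\]
Under $\mathbf P'$, the process $\exp(4s^2\norm{W_k}^2/u)$ is a submartingale and $W_b\sim\gamma_{3s}$. Since $48s^3/u\le1/2$, Doob's $L^2$ inequality bounds the last expectation by
\[
4\,(1-48s^3/u)^{-d/2}\le4e^{48s^3d/u}.
\]
The lemma follows from data processing and $m\log9+\log4\le8\cdot4^r$.
\end{proof}

\begin{lemma}\label{lem:profile}
For $0<s\le2h$, we have $\Pk_0(\rho^{(0)}*\gamma_s)\lesssim\sqrt{\ell h}\,s^{-3/2}$.
\end{lemma}
\begin{proof}
Let $\mu^{(r)}=\rho^{(r)}*\gamma_{s_r/2}$. The second measure in Lemma~\ref{lem:renyi} equals $\mu^{(r+1)}*\gamma_{s_r+u}$. Suppose that $u\ge96s_r^3$ and that $K$ is at least the bound in that lemma. The two parts of Theorem~\ref{thm:peak} then give
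\begin{equation}\label{eq:onestep}
\Pk_{u\sqrt K/4}(\rho^{(r)}*\gamma_{2u})\le\Pk_{u\sqrt K}(\mu^{(r+1)})+4\sqrt K/u .
\end{equation}

For $1\le r\le r_*$, set
\[
K_r=200\,(\ell+4^r+s_r^2d+s_r^3\Gamma^2),\qquad\lambda_r=s_r\sqrt{K_r}/16 .
\]
For $r<r_*$, the choice $u=s_r/4$, $K=K_r$ is admissible in~\eqref{eq:onestep}, because $s_r\le1/20$. As $4\lambda_r\le\lambda_{r+1}$, we get
\[
\Pk_{\lambda_r}(\mu^{(r)})\le\Pk_{\lambda_{r+1}}(\mu^{(r+1)})+16\sqrt{K_r}/s_r .
\]
At the coarsest scale, \eqref{eq:tweedie} gives $\pk_{\mu^{(r_*)}}\le160\sqrt d$. Summing over the scales,
\[
\Pk_{\lambda_1}(\mu^{(1)})\lesssim\sum_{r=1}^{r_*}\Bigl(\frac{\sqrt\ell+2^r}{4^rh}+\sqrt d+\sqrt{s_r}\,\Gamma\Bigr)\lesssim\frac{\sqrt\ell}h+r_*\sqrt d+\Gamma\lesssim\frac{\sqrt\ell}h .
\]
In the last step we used $r_*\le\log(\Gamma/c_0)\le2\ell/c_0$ and $\sqrt{d\ell}\le\Gamma=c_0/h$.

It remains to pass to $r=0$. If $1536h^3\le s\le2h$, take $u=s/2$. The bound in Lemma~\ref{lem:renyi} is then at most $2\ell+8+2304c_0^2h/s$, which is at most $K:=9\ell h/s$. Also $u\sqrt K\le3h\sqrt\ell\le\lambda_1$. Thus~\eqref{eq:onestep} gives
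\[
\Pk_0(\rho^{(0)}*\gamma_s)\le\Pk_{\lambda_1}(\mu^{(1)})+24\sqrt{\ell h}\,s^{-3/2}\lesssim\sqrt{\ell h}\,s^{-3/2}.
\]
If $s<1536h^3$, then $ds\lesssim h$, and the bound $\sqrt d/s$ from~\eqref{eq:tweedie} suffices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:avoid}]
Apply Lemma~\ref{lem:F} to $Y_j$ conditioned on $E_j$. By Lemma~\ref{lem:profile},
\[
\E[F(Y_j)\mid E_j]\lesssim h\sqrt{d\ell}+c_0\,(h\sqrt{d\ell})^{1/2}+c_0^2\lesssim c_0 .
\]
But $F(Y_j)>1/2$ on $E_j$. For small $c_0$ this is a contradiction.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:cold} and~\ref{thm:warm}}\label{app:finish}

Fix $c_0$ as above. Given $h$ as in~\eqref{eq:step} with $c\le c_0/8$, define $\ell$ by $h\sqrt{\ell(d+\ell)}=c_0$. Then $\ell\ge c_0L/c$, so~\eqref{eq:params} holds.

Consider first a feasible start. By Lemma~\ref{lem:grad}, $\Pr(\norm{g(X_k)}>\Gamma)\le e^{-\ell}$ for each $k$. At the first time the chain is outside $\cG$, either its gradient has norm greater than $\Gamma$ or the event of Proposition~\ref{prop:avoid} occurs, with $j$ the number of moves accepted so far. Hence $\mu_k(\cG^{\rm c})\le2(k+1)e^{-\ell}$, and Lemma~\ref{lem:good} gives $\int\eta\,\D\mu_k\le(2k+5)e^{-\ell}$. For an $M_0$-warm start, the same lemma directly gives $\int\eta\,\D\mu_k\le6M_0e^{-\ell}$.

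To treat both cases together, put $M=(e\kappa)^d$ and $M_0=1$ in the first, and $M=M_0$ in the second. Every $\mu_n$ is $M$-warm, and Lemma~\ref{lem:entropy} gives
\[
\norm{\mu_n-\pi}_{\TV}\le e^{-hn/(16\kappa)}\sqrt{\log M}+18M_0(n+1)^2e^{-\ell}.
\]
Choose
\[
\delta=\frac{\eps^2}{4\log(eM)},\qquad n=\Bigl\lceil\frac{16\kappa}h\log\frac{2\log(eM)}\delta\Bigr\rceil .
\]
The first term is at most $\delta/2$. We have $M_0(n+1)^2/\delta\le c^{-2}e^{CL}$ for an absolute constant $C$, while $\ell\ge c_0L/c$ and $L\ge1$. So the second term is also at most $\delta/2$ once $c$ is small enough.

Finally, $t\log t-t+1\le|t-1|\log(eM)$ for $0\le t\le M$. Therefore
\[
\alpha W_2^2(\mu_n,\pi)\le2\KL(\mu_n\,\|\,\pi)\le4\log(eM)\,\norm{\mu_n-\pi}_{\TV}\le\eps^2 .
\]
Since $n\lesssim\kappa\sqrt{L(d+L)}\log(\log(eM)/\eps)$, Theorem~\ref{thm:warm} follows. For a feasible start the last logarithm is $O(L)$, which proves Theorem~\ref{thm:cold}.\qed

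\section{Proof of the lower bound}\label{app:lower}

\subsection{High-level overview of the proof}

Small steps explore a flat direction slowly, and large steps create traps. We assume the hypotheses of Theorem~\ref{thm:lower} throughout. By the choice of its constants, we may take $\Lambda/\sqrt d$ and $\eps$ smaller than any given absolute constant. In this appendix $\ell$ is a free parameter, unrelated to~\eqref{eq:params}.

\begin{proposition}[small steps]\label{prop:slow}
Let $h\le1/4$ and $V(x)=x_1^2/(2\kappa)+\sum_{i\ge2}x_i^2/2$. Then
\[
\tmix(\eps,\mu_\star;\TV)\gtrsim\frac{\kappa\log(1/\eps)}{h\log\kappa},\qquad\tmix(\eps,\mu_\star;\sqrt{\chi^2})\gtrsim\frac\kappa h,
\]
and some $2$-warm $\mu_0$ has $\tmix(\eps,\mu_0;\TV)\gtrsim\kappa h^{-1}\log(1/\eps)$.
\end{proposition}

Call a set $S$ a \emph{trap} if $A(x)\le(\kappa d)^{-3}$ for all $x\in S$.

\begin{proposition}[large steps]\label{prop:traps}
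There are absolute constants $c_1,C_1>0$ with the following property. If $10\le\ell\le c_1d$ and $h\ge C_1\Lambda/\sqrt{d\ell}$, then each of the following holds for some target with $\frac14I_d\preceq\nabla^2V\preceq I_d$ and mode at the origin.
\begin{enumerate}
\item[(i)] There is a trap $S$ with $\pi(S)\ge\frac14e^{-\ell/2}$.
\item[(ii)] There is a trap $S$ with $\mu_\star(S)\ge\frac18e^{-\ell/2}$ and $\pi(S)\le e^{-2\ell}$.
\end{enumerate}
\end{proposition}

We prove Proposition~\ref{prop:traps} in Section~\ref{app:traps} and Proposition~\ref{prop:slow} in Appendix~\ref{app:gaussian}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $\ell=\log(1/\eps)$ for (a), $\ell=c_1d$ for (b), and $\ell=\log(M_0/\eps)$ for (c). If $h<C_1\Lambda/\sqrt{d\ell}$, then $h\le1/4$ and Proposition~\ref{prop:slow} gives the claim.

Otherwise, we show that the mixing time exceeds $(\kappa d)^2$, which is enough in all three cases. Let $n\le(\kappa d)^2$. A chain started in a trap makes no move in its first $n$ steps with probability at least $3/4$. For the trap in (ii) and the start $\mu_\star$, this gives
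\[
\mu_n(S)-\pi(S)\ge\tfrac1{16}e^{-\ell/2}>e^{-\ell},\qquad
\chi^2(\mu_n\,\|\,\pi)\ge\frac{(\mu_n(S)-\pi(S))^2}{\pi(S)}\ge\frac{e^\ell}{256}>1 .
\]
These inequalities prove (a) and (b). For (c), shrink the trap in (i) until $\pi(S)=5e^{-\ell}$. Let $\mu_0/\pi$ equal $M_0$ on $S$ and a constant elsewhere, which is possible because $M_0\pi(S)=5\eps\le1$. Then $\mu_0$ is $M_0$-warm, and $\mu_n(S)-\pi(S)\ge(\frac34M_0-1)\pi(S)\ge\frac54\eps$.
\end{proof}

\subsection{Construction of the traps}\label{app:traps}

We use product targets $\pi=\pi_1^{\otimes d}$, for which $a(x,y)=\prod_ia_1(x_i,y_i)$. For a law $\nu_1$ on $\R$, let $\bar a(\nu_1)$ be the mean of $a_1(x,y)$ when $x\sim\nu_1$ and $y$ is the one-dimensional proposal from $x$. Then
\begin{equation}\label{eq:product}
\int A\,\D\nu_1^{\otimes d}\le\bar a(\nu_1)^d,\qquad\bar a(\pi_1)=1 .
\end{equation}
The \emph{Gaussian target} has $\pi_1=\Nor(0,2)$. The \emph{cosine target} has $\pi_1\propto e^{-v}$, where
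\[
v(x)=\frac{x^2}4-\frac h4\cos\frac x{\sqrt h},\qquad\frac14\le v''\le\frac34 .
\]
The density of the latter is within a factor $e^{h/2}$ of that of $\Nor(0,2)$.

\begin{lemma}\label{lem:cosine}
There are absolute constants $h_0,c_2,C_2>0$ such that the following holds for the cosine target with $h\le h_0$. First, $\bar a(\Nor(0,1))\le1+C_2h^2$. Second, for $b_1\in\{\pi_1,\Nor(0,1)\}$ and $0<t\le1/2$, there is a law $\nu_1$ with
\[
D_2(\nu_1\,\|\,b_1)\le t^2,\qquad\bar a(\nu_1)\le\bar a(b_1)-c_2th .
\]
\end{lemma}
\begin{proof}
Let $x\sim b_1$ and $y=x-hv'(x)+\sqrt{2h}\,\xi$ with $\xi\sim\Nor(0,1)$. Put $U=x/\sqrt h$ and $R=1+x^2+\xi^2$. The quadratic part of $v$ cancels in the first three terms of~\eqref{eq:loga}, so
\begin{align}
\log a_1(x,y)&=\tfrac h4\Psi(U,y/\sqrt h)+\tfrac h4\bigl(v'(x)^2-v'(y)^2\bigr),\label{eq:cos}\\
\Psi(p,q)&=\cos q-\cos p+\tfrac12(q-p)(\sin p+\sin q).\notag
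\end{align}
We have $|v'(x)|\le|x|$, $|y-x|\lesssim\sqrt{hR}$ and $|\partial_q\Psi|\le|q-p|$. Consequently,
\[
\log a_1=\tfrac h4\Psi(U,U+\sqrt2\,\xi)+O(h^{3/2}R),\qquad|\log a_1|\lesssim hR .
\]
Both choices of $b_1$ have density $O(e^{-x^2/4})$. For small $h$ it follows that
\begin{equation}\label{eq:linearize}
\E|a_1-1-\log a_1|\lesssim h^2 .
\end{equation}

Let $\nu_1=(1+t(\cos U-\E\cos U))\,b_1$. This is a probability density with $\chi^2(\nu_1\,\|\,b_1)\le t^2$. A Gaussian integration gives $\E_\xi\Psi(U,U+\sqrt2\,\xi)=-(1-2/e)\cos U$, and hence
\[
\bar a(\nu_1)-\bar a(b_1)=t\,\E[(a_1-1)(\cos U-\E\cos U)]=-\tfrac{th}4(1-2/e)\Var(\cos U)+O(th^{3/2}).
\]
As $h\to0$ the variance tends to $1/2$, because $b_1$ is within a factor $e^{h/2}$ of a fixed Gaussian. This proves the second assertion.

For the first, let $b_1=\Nor(0,1)$. By~\eqref{eq:linearize}, it suffices to show that $\E\log a_1=O(h^2)$. Replace $y$ by $\bar y=(1-h/2)x+\sqrt{2h}\,\xi$. Since $|y-\bar y|\le h^{3/2}$, inequality~\eqref{eq:dloga} shows that this changes $\E\log a_1$ by $O(h^2)$. The pair $(x,\bar y)$ is Gaussian, and both variances lie in $[1,1+2h]$. If $z\in\{x,\bar y\}$ and $\zeta\in\{1,x,\bar y,(\bar y-x)/\sqrt h\}$, then
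\[
\bigl|\E[\zeta e^{\mathrm iz/\sqrt h}]\bigr|\lesssim h^{-1/2}e^{-1/(2h)}\lesssim h .
\]
Thus $\E\Psi(U,\bar y/\sqrt h)=O(h)$. Likewise, from $v'(z)^2=z^2/4+\frac{\sqrt h}4z\sin(z/\sqrt h)+O(h)$ we get $\E[v'(x)^2-v'(\bar y)^2]=O(h)$. Now apply~\eqref{eq:cos}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:traps}]
Put $t=\sqrt{\ell/(2d)}\le1/2$, so that $thd\ge C_1\Lambda/\sqrt2$. Let $b=\pi$ in case (i) and $b=\mu_\star$ in case (ii). We find a target and a product law $\nu$ such that
\begin{equation}\label{eq:goal}
D_2(\nu\,\|\,b)\le t^2d=\ell/2,\qquad\int A\,\D\nu\le e^{-4\Lambda}.
\end{equation}

In case (i), if $h\le h_0$, use the cosine target. Lemma~\ref{lem:cosine} and~\eqref{eq:product} give $\int A\,\D\nu\le e^{-c_2thd}$, which suffices for large $C_1$. If $h>h_0$, use the Gaussian target and $\nu=\gamma_{2(1-t)}$. Then $D_2(\nu\,\|\,\pi)=-\frac d2\log(1-t^2)\le t^2d$. Lemma~\ref{lem:gaussian} gives $\int A\,\D\nu\le e^{-h_0^2td/16}$, which suffices because $td\ge\sqrt d$.

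In case (ii), if $h^2\ge128\Lambda/d$, use the Gaussian target and $\nu=\mu_\star$. Lemma~\ref{lem:gaussian} gives $\int A\,\D\nu\le(1+16\Lambda/d)^{-d/2}\le e^{-4\Lambda}$. If $h^2<128\Lambda/d$, then $h\le h_0$ and we use the cosine target. Lemma~\ref{lem:cosine} gives $\int A\,\D\nu\le\exp(128C_2\Lambda-c_2thd)$, which again suffices for large $C_1$.

Given~\eqref{eq:goal}, the trap $S_0=\{A\le e^{-3\Lambda}\}$ has $\nu(S_0)\ge1/2$ by Markov's inequality. By Cauchy--Schwarz, $b(S_0)\ge\nu(S_0)^2e^{-D_2(\nu\|b)}\ge\frac14e^{-\ell/2}$. This proves (i).

For (ii), take $S=S_0\cap\{\norm x^2\le3d/2\}$. Chi-squared tail bounds give an absolute $c_3>0$ with
\[
\gamma_1(\norm x^2>3d/2)\le e^{-c_3d},\qquad\gamma_2(\norm x^2\le3d/2)\le e^{-c_3d}.
\]
In case (ii) the cosine target is used only when $h^2<128\Lambda/d\le c_3^2$. Both targets therefore satisfy $\pi\le e^{c_3d/2}\gamma_2$. If $c_1\le c_3/4$, we obtain $\pi(S)\le e^{-2\ell}$ and $\mu_\star(S)\ge\frac14e^{-\ell/2}-e^{-4\ell}\ge\frac18e^{-\ell/2}$.
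\end{proof}

\section{Calculations for Gaussian targets}\label{app:gaussian}

\begin{proof}[Proof of Lemma~\ref{lem:gaussian}]
Put $q=h^2/4$. Since $\pi Q=\gamma_{2(1+q)}$,
\[
\E[a(x,y)\mid x]=\frac{(\pi Q)(x)}{\pi(x)}=(1+q)^{-d/2}\exp\Bigl(\frac{q\norm x^2}{4(1+q)}\Bigr).
\]
Integrating against $\gamma_{2(1-t)}$ gives $(1+q-(1-t)q)^{-d/2}=(1+tq)^{-d/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slow}]
Both $\norm{\mu_n-\pi}_{\TV}$ and $\chi_n^2:=\chi^2(\mu_n\,\|\,\pi)$ are nonincreasing in $n$. As in \citet{wu22}, we obtain lower bounds on them from the spectral theorem for $T$.

For the warm start, let $f(x)=\sin(x_1/\sqrt\kappa)$ and $\mu_0=(1+f)\pi$. Then $\E_\pi f^2\ge3/8$, and
\[
\E_\pi[f\,(f-Tf)]\le\frac1{2\kappa}\,\E_{x\sim\pi,\,y\sim Q_x}(y_1-x_1)^2\le\frac{3h}{2\kappa}.
\]
For even $n$, Jensen's inequality for the spectral measure of $f$ gives
\[
2\norm{\mu_n-\pi}_{\TV}\ge\E_\pi[f\,T^nf]\ge\tfrac38(1-4h/\kappa)^n .
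\]
This proves the last claim.

Now start from $\mu_\star$, which is $\sqrt\kappa$-warm for this target. For a quadratic potential, only the last term of~\eqref{eq:loga} survives. Given $x$ and $y_2,\dots,y_d$, the probability $A(x,y)$ is therefore a nonincreasing function of $y_1^2$, and the two are negatively correlated. Hence
\[
\E_{y\sim Q_x}[(y_1^2-x_1^2)A(x,y)]\le A(x)\,\E_{y\sim Q_x}[y_1^2-x_1^2]\le2h .
\]
At time $n_0=\lfloor\kappa/(8h)\rfloor\ge2$, it follows that $\int x_1^2\,\D\mu_{n_0}\le1+2hn_0\le\kappa/2$. The function $\cos(x_1/\sqrt\kappa)$ thus has mean at least $3/4$ under $\mu_{n_0}$, whereas its mean under $\pi$ is $e^{-1/2}$. Consequently $\norm{\mu_{n_0}-\pi}_{\TV}\ge1/14$ and $\chi^2_{n_0}\ge1/49$, so both mixing times exceed $n_0$.

For $n\ge n_0$, Jensen's inequality for the spectral measure of $\mu_\star/\pi-1$ gives $\chi_n^2/\chi_0^2\ge(\chi_{n_0}^2/\chi_0^2)^{n/n_0}$. We have $1/49\le\chi_0^2\le\sqrt\kappa$, and warmness gives $\chi_n^2\le2\sqrt\kappa\,\norm{\mu_n-\pi}_{\TV}$. Together these yield
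\[
\norm{\mu_n-\pi}_{\TV}\ge(98\sqrt\kappa)^{-2n/n_0},
\]
which proves the first claim.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Altschuler and Chewi(2024)]{altschuler24}
J.~M. Altschuler and S.~Chewi. Faster high-accuracy log-concave sampling via algorithmic warm starts. \emph{J. ACM}, 71(3), 2024.

\bibitem[Bakry et~al.(2014)]{bgl14}
D.~Bakry, I.~Gentil, and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem[Chen et~al.(2026a)]{ccrz26}
F.~Chen, S.~Chewi, A.~Rakhlin, and M.~S. Zhang. Exact simulation of diffusions and improved algorithms for log-concave sampling. arXiv:2608.05022, 2026.

\bibitem[Chen et~al.(2026b)]{cclz26}
F.~Chen, S.~Chewi, J.~Lu, and M.~S. Zhang. High-accuracy simulation of Picard HMC, part I: Gaussian cloud correction. arXiv:2609.38710, 2026.

\bibitem[Chen et~al.(2020)]{chen20}
Y.~Chen, R.~Dwivedi, M.~J. Wainwright, and B.~Yu. Fast mixing of Metropolized Hamiltonian Monte Carlo: benefits of multi-step gradients. \emph{J. Mach. Learn. Res.}, 21, 2020.

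\bibitem[Chen and Gatmiry(2023)]{chen23}
Y.~Chen and K.~Gatmiry. A simple proof of the mixing of Metropolis-adjusted Langevin algorithm under smoothness and isoperimetry. arXiv:2304.04095, 2023.

\bibitem[Chewi et~al.(2021)]{chewi21}
S.~Chewi, C.~Lu, K.~Ahn, X.~Cheng, T.~Le~Gouic, and P.~Rigollet. Optimal dimension dependence of the Metropolis-adjusted Langevin algorithm. In \emph{COLT}, 2021. arXiv:2012.12810.

\bibitem[Christensen et~al.(2005)]{christensen05}
O.~F. Christensen, G.~O. Roberts, and J.~S. Rosenthal. Scaling limits for the transient phase of local Metropolis--Hastings algorithms. \emph{J. R. Stat. Soc. B}, 67, 2005.

\bibitem[Dwivedi et~al.(2019)]{dwivedi19}
R.~Dwivedi, Y.~Chen, M.~J. Wainwright, and B.~Yu. Log-concave sampling: Metropolis--Hastings algorithms are fast. \emph{J. Mach. Learn. Res.}, 20, 2019.

\bibitem[Eberle(2014)]{eberle14}
A.~Eberle. Error bounds for Metropolis--Hastings algorithms applied to perturbations of Gaussian measures in high dimensions. \emph{Ann. Appl. Probab.}, 24, 2014.

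\bibitem[Kuntz et~al.(2018)]{kuntz18}
J.~Kuntz, M.~Ottobre, and A.~M. Stuart. Non-stationary phase of the MALA algorithm. \emph{Stoch. Partial Differ. Equ. Anal. Comput.}, 6, 2018.

\bibitem[Lee et~al.(2020)]{lee20}
Y.~T. Lee, R.~Shen, and K.~Tian. Logsmooth gradient concentration and tighter runtimes for Metropolized Hamiltonian Monte Carlo. In \emph{COLT}, 2020.

\bibitem[Lee et~al.(2021)]{lee21}
Y.~T. Lee, R.~Shen, and K.~Tian. Lower bounds on Metropolized sampling methods for well-conditioned distributions. In \emph{NeurIPS}, 2021.

\bibitem[Negrea(2022)]{negrea22}
J.~Negrea. \emph{Approximations and Scaling Limits of Markov Chains with Applications to MCMC and Approximate Inference}. PhD thesis, University of Toronto, 2022.

\bibitem[Oberd\"orster(2026)]{oberdorster26}
S.~Oberd\"orster. High-probability uniform mixing via Dobrushin contraction and accelerated Hamiltonian Monte Carlo. arXiv:2611.21305, 2026.

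\bibitem[OpenAI(2026)]{openai26}
OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, September 2026.

\bibitem[Pisier(1986)]{pisier86}
G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206. Springer, 1986.

\bibitem[Qin(2026)]{qin26}
Q.~Qin. A spectral gap for Metropolis-adjusted Langevin algorithm with a uniformly randomized step size. arXiv:2609.05847, 2026.

\bibitem[Verd\'u(2010)]{verdu10}
S.~Verd\'u. Mismatched estimation and relative entropy. \emph{IEEE Trans. Inform. Theory}, 56, 2010.

\bibitem[Wu et~al.(2022)]{wu22}
K.~Wu, S.~Schmidler, and Y.~Chen. Minimax mixing time of the Metropolis-adjusted Langevin algorithm for log-concave sampling. \emph{J. Mach. Learn. Res.}, 23, 2022.

\bibitem[Zhang et~al.(2026)]{zhang26}
M.~S. Zhang, J.~M. Altschuler, and S.~Chewi. Algorithmic warm starts for Hamiltonian Monte Carlo. arXiv:2603.22741, 2026.

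\end{thebibliography}

\end{document}
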